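\documentclass[12pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}

\title{Homogenization of random parabolic operators in the plane.
The critical stochastic heat flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}

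\begin{document}
\maketitle

\begin{abstract}
We study divergence form parabolic operators in the plane whose coefficients are
random, stationary and of finite range in space and time, under the diffusive
scaling. The coefficients need not be smooth, close to a constant, or independent
at different times. For solutions with an exponential profile, which describe the
tails of the fundamental solution, we find the time at which homogenization fails
and the limit that replaces it. This time is
$N_\eps=\exp\{(4\pi\sigma^{-2}+o(1))\eps^{-4}\}$, where $\sigma^2$ is a variance,
assumed positive, that is expressed through the correctors. On shorter intervals
the normalized solution has a deterministic limit. On intervals of order $N_\eps$
it converges in law to the critical two-dimensional stochastic heat flow.
\end{abstract}

\section{Introduction}

Our aim is to find out for how long a parabolic equation with rapidly oscillating
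random coefficients behaves like a deterministic one, and to identify the
stochastic model that takes over afterwards. We consider the equation
\begin{equation}\label{eq}
\partial_tu^\eps=\dv\Big(a\Big(\frac x\eps,\frac t{\eps^2}\Big)\nabla u^\eps\Big),
\qquad x\in\R^2 .
\end{equation}
The matrix $a$ is measurable and uniformly elliptic, and it is a local function of
a Poisson process in space-time.

On bounded time intervals $u^\eps$ converges to a solution $u^0$ of an equation
with constant coefficients \cite{ZKO}, which we normalize to be
$\partial_tu^0=\frac12\Delta u^0$. For coefficients that are periodic in space and
random in time, Kleptsyna, Piatnitski and Popier \cite{KPP} found the next term.
After the corrector is subtracted, $\eps^{-1}(u^\eps-u^0)$ converges in law to the
solution of a stochastic PDE. Its noise is additive, because on a bounded interval
the fluctuations of the medium act, to leading order, on the deterministic function
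$u^0$.

The noise need not remain a correction. Let $\e$ be a unit vector, and take as
initial function $e^{-\e\cdot x}$ times a slowly varying amplitude. This is the
local shape of the fundamental solution far from its centre. The gradient of the
solution now stays proportional to the solution, so the noise acts multiplicatively
and its effect accumulates. Formally, the amplitude obeys
$\partial_tZ=\frac12\Delta Z+\eps^2\sigma Z\dot W$ with a space-time white noise
$\dot W$. In the plane this equation has no It\^o solution. The object that plays
the role of its solution is the critical stochastic heat flow of Caravenna, Sun and
Zygouras \cite{CSZ}. It is a one-parameter family $\cZ^\vartheta_{s,t}(dx,dy)$ of
non-Gaussian random measures.

We prove (Theorem \ref{t1}, Section \ref{s_main}) that this flow is the long time
limit of \eqref{eq}. If $\sigma>0$, there are deterministic
$\kappa_\eps\to\frac12$, $v_\eps\to\e$ and $N_\eps$, with
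$$
\eps^4\log N_\eps\longrightarrow 4\pi/\sigma^2,
$$
such that the following holds. Let $n=e^\vartheta N_\eps$ and
$u^\eps(x,0)=e^{-\e\cdot x}\phi(x/\sqrt n)$ with $\phi\in C_c(\R^2)$. Then, with
$y_t=ntv_\eps+\sqrt n\,y$,
$$
e^{\e\cdot y_t-\kappa_\eps nt}\,u^\eps(y_t,nt)\,dy\ \longrightarrow\
\int\phi(x)\,\cZ^\vartheta_{0,t}(dx,dy)\qquad\text{in law.}
$$
If $n=o(N_\eps)$, the limit is instead the solution of the heat equation (Theorem
\ref{t2}). For the unscaled operator $\partial_t-\dv(a\nabla)$ this means that the
fundamental solution at time $t$, averaged over windows of size $\sqrt t$, ceases to
be self-averaging at the distance
$$
|x|\sim(4\pi/\sigma^2)^{1/4}\,t\,(\log t)^{-1/4}.
$$

The critical window for the variance of the noise has relative width $\eps^4$, while
homogenization gives this variance only up to a factor $1+o(1)$. Moreover, the medium
is correlated in time and its oscillations are of order one. For these reasons we do
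not expand in the noise. We show that a change of scale by a fixed factor acts on the
first four cumulants of the propagator as a polynomial map, up to errors that are
summable over the scales. The linear part of this map contracts all directions but
one. In the remaining direction a coupling constant grows slowly, and $N_\eps$ is,
up to a constant factor, the time at which it reaches a fixed level. The mollified
stochastic heat equation is governed by the same map, and this allows us to compare
the two models.

Quantitative homogenization of \eqref{eq} was developed by Armstrong, Bordas and
Mourrat \cite{ABM}, whose regularity theorem we use. Sharp error estimates are given
in \cite{GX}. The analysis of \cite{KPP} was extended to another scaling in
\cite{KPP2} and to nonlocal operators in \cite{KPP3}. For elliptic equations,
Gaussian fluctuations were obtained in \cite{GM,DGO}. All these results describe a
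small correction to a deterministic limit.

That the tails of a diffusion in a time dependent medium lead to the multiplicative
stochastic heat equation was predicted in \cite{LT,BL}. In dimension one this has
been proved for general flows of kernels that are independent in time \cite{Par};
see also \cite{DPS} for the averaging process. The Gaussian regime for random walks
in such media is treated in \cite{DP}, and for time-correlated potentials in
\cite{GRZ,Kot}. The critical flow was constructed from directed polymers in
\cite{CSZ}. Tsai \cite{Tsai} characterized it by its moments and obtained it from
the mollified stochastic heat equation. A universality theorem for it is given by
Drillick, Hou and Parekh \cite{DHP}. To our knowledge, the critical flow has not
previously been derived from an environment correlated in time, or from
\eqref{eq}.

Several of our tools are borrowed. Variance bounds by resampling are used as in
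\cite{GO}, and our formula for $\sigma^2$ is a parabolic analogue of that in
\cite{BSW}. The final replacement of time blocks follows the Lindeberg arguments of
\cite{CSZ,Tsai}. Renormalization was applied to dynamic environments in \cite{BK}
and to critical polymers on hierarchical graphs in \cite{Cl}.

\section{The setup}

Let $\omega$ be a Poisson process on $\R^2\times\R\times\mathbb M$ with intensity
$dx\,dt\,\nu(dm)$, where $\nu$ is a finite measure on a standard Borel space of
marks. We write $\tau_{x,t}$ for the shifts and set
$a(x,t)=\tilde a(\tau_{x,t}\omega)$. The measurable matrix function $\tilde a$
satisfies the following conditions.
\begin{itemize}
\item[{\bf H1}] It is symmetric, and
$\lambda|\xi|^2\le\tilde a(\omega)\xi\cdot\xi\le\lambda^{-1}|\xi|^2$ for some
$\lambda>0$ and all $\omega$, $\xi$.
\item[{\bf H2}] It depends only on the points of $\omega$ with $|x|\le r_0$ and
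$|t|\le r_0$.
\end{itemize}
These conditions are preserved by linear changes of $x$. We may therefore assume
that the homogenized operator is $\partial_t-\frac12\Delta$. We fix a unit vector
$\e$. A third condition, the positivity of $\sigma$, is stated in the next section.

When dealing with \eqref{eq}, we place a point $(x,t,m)$ of $\omega$ at
$(\eps x,\eps^2t)$ and understand the shifts accordingly. The coefficient at time
$t$ then depends only on points whose times are within $\delta=r_0\eps^2$ of $t$.
The $\sigma$-algebra generated by the points before time $t$ is $\cF_{<t}$.

We denote by $G^\eps(s,x;t,y)$ the fundamental solution of \eqref{eq}, by
$p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ the heat kernel, and by $P_t$ the convolution
with $p_t$. Products of kernels are compositions, and $fX$, $Xf$ are the left and
right actions of a kernel $X$ on a function. The norm of $L^p(\Omega)$ is
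$\|\cdot\|_p$. Constants do not depend on $\eps$, which is always small, and $o(1)$
refers to $\eps\to0$. The letter $\kk$ stands for a function $Ce^{-c|x|^2}$, with
constants that may change from line to line. Finally,
$$
\Phi_n(x)=n^{-1}e^{-\rho|x|/\sqrt n},\qquad \rho=200,\quad n\in[1,\infty).
$$
One checks directly that $\Phi_s*\Phi_t\le C\Phi_{s+t}$ and
$\Phi_s^2*\Phi_t^2\le C(s\wedge t)^{-1}\Phi_{s+t}^2$.

\section{Homogenization results}

This section collects the known results that we use. Aronson's estimate \cite{Aro}
holds for every coefficient satisfying {\bf H1}:
\begin{equation}\label{aro}
0\le G^\eps(s,x;t,y)\le C(t-s)^{-1}e^{-c|y-x|^2/(t-s)} .
\end{equation}
The homogenization theorem of \cite{ZKO} and Nash's H\"older estimate give locally
uniform convergence of $G^\eps$ to the heat kernel. Hence, by \eqref{aro} and
stationarity, for all $p,T<\infty$,
\begin{equation}\label{hom}
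\|G^\eps(s,x;t,y)-p_{t-s}(y-x)\|_p\le o(1)\,\kk(y-x),\qquad1\le t-s\le T .
\end{equation}

In the next statements $\eps=1$. Let $\mathcal C=\{|x|\le r_0+2,\ |t|\le r_0+1\}$ and
$\mathcal Q_R=\{|x|<R,\ 0<r_0+1-t<R^2\}$. By \cite[Theorem 1.2]{ABM} and the
Caccioppoli inequality, there is a random variable $\mathcal Y$ with all moments
finite such that every solution in $\mathcal Q_R$, $R\ge R_0$, satisfies
\begin{equation}\label{lip}
\|\nabla u\|_{L^2(\mathcal C)}\le\mathcal Y\,R^{-1}
\Big(\frac1{|\mathcal Q_R|}\int_{\mathcal Q_R}u^2\Big)^{1/2}.
\end{equation}
The same theorem provides a solution $\e\cdot x+\chi(x,t)$ in the whole space-time,
unique up to a constant, such that the quadratic mean of $\chi$ on $\mathcal Q_R$
is a.s. $o(R)$ as $R\to\infty$. The field $\nabla\chi$ is stationary, and by
\eqref{lip} its norm in $L^2(\mathcal C)$ has all moments. The same facts hold for the
backward equation $-\partial_tu=\dv(a\nabla u)$, whose corrector we call $\chi_-$.

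Let $a^m$ be the coefficient obtained by adding the point $(0,0,m)$ to $\omega$. Let
$\psi$ be the finite energy solution of
$$
\partial_t\psi-\dv(a^m\nabla\psi)=\dv\big((a^m-a)(\e+\nabla\chi)\big)
$$
that vanishes for $t<-r_0$. We set
\begin{equation}\label{sigma}
\begin{gathered}
\Xi_m=\iint(\e+\nabla\chi_-)\cdot(a^m-a)(\e+\nabla\chi+\nabla\psi)\,dx\,dt,\\
\sigma^2=\int_{\mathbb M}\E\big\{(\E[\Xi_m\,|\,\cF_{<0}])^2\big\}\,\nu(dm).
\end{gathered}
\end{equation}
By the energy estimate, $\sigma^2$ is finite. Our last assumption is
\begin{itemize}
\item[{\bf H3}] $\sigma>0$.
\end{itemize}

\begin{remark}
Let $a=(1+q\mathbf 1_{\mathcal I})\mathbf I$, where $q>-1$ and $\mathcal I$ is the
union of the space-time unit balls centred at the Poisson points. The usual Neumann
series for $\nabla\chi$, $\nabla\chi_-$ and $\nabla\psi$ show that $\E\,\Xi_m$ is real
analytic in $q$. They also give $\E\,\Xi_m=cq+O(q^2)$, where $c>0$ is the mean volume
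that a new ball adds to $\mathcal I$. Since
$\sigma^2\ge\nu(\mathbb M)(\E\,\Xi_m)^2$, condition {\bf H3} holds for all
contrasts $q$ outside a discrete set.
\end{remark}

\subsection{The stochastic heat flow}\label{s_shf}

Let $\dot W^\eps$ be space-time white noise convolved in space with
$\eps^{-2}\jmath(\cdot/\eps)$, where $\jmath\in C_c^\infty(\R^2)$ is a radial
probability density. Let $Y_{s,t}(x,y)$ be the propagator of the It\^o equation
\begin{equation}\label{she}
\partial_tY=\tfrac12\Delta Y+\beta Y\dot W^\eps,\qquad
\beta^2=\frac{2\pi}{|\log\eps|}+\frac{\pi(\vartheta+c_\jmath)}{|\log\eps|^2},
\end{equation}
where $c_\jmath$ is the constant specified in \cite{Tsai}. We use three facts.
\begin{itemize}
\item[(i)] As $\eps\to0$, the measures $Y_{s,t}(x,y)\,dx\,dy$ converge in law,
jointly in $s<t$ and in the vague topology, to the stochastic heat flow
$\cZ^\vartheta_{s,t}$ \cite{Tsai}.
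\item[(ii)] The second moments of $\langle\phi,Y_{s,t}\phi\rangle$,
$\phi\in C_c^\infty$, converge to those of the limit \cite{BC,GQT}. For
$0\le\phi\not\equiv0$, the variance of $\cZ^\vartheta_{0,1}(\phi\otimes\phi)$ is the
integral of $t\mapsto\int_0^\infty e^{\vartheta u}t^{u-1}du/\Gamma(u)$ against a
positive weight that does not depend on $\vartheta$. It thus increases continuously
from $0$ to $\infty$ with $\vartheta$.
\item[(iii)] The flow $T^{-1}\cZ^\vartheta_{Ts,Tt}(d(\sqrt Tx),d(\sqrt Ty))$ has the
law of $\cZ^{\vartheta+\log T}$ \cite{CSZ}.
\end{itemize}

\section{Technical statements}

\subsection{Normalization and the first moment}

Let $\mathcal G$ be generated by the points with times in $[-\delta,\delta]$. Put
$\mathcal H=L^2(\Omega,\mathcal G)$, and let $\mathsf E$ be the expectation, viewed
as a projection in $\mathcal H$. For $t\ge1$, $\theta\in\mathbb C^2$ and
$F\in\mathcal H$ define
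$$
\widetilde\T^t_\theta F=\E\Big[\int G^\eps(0,0;t,y)\,e^{(\e+\theta)\cdot y}\,
F\circ\tau_{y,t}\,dy\ \Big|\ \mathcal G\Big].
$$
Conditioning on $\cF_{<t+\delta}$ gives
$\widetilde\T^{t+t'}_\theta=\widetilde\T^t_\theta\widetilde\T^{t'}_\theta$. As
$F\circ\tau_{y,t}$ is independent of $\mathcal G$, the conditional Cauchy--Schwarz
inequality and \eqref{hom} yield, with $\theta^2=\theta\cdot\theta$,
\begin{equation}\label{close}
\big\|\widetilde\T^t_\theta-e^{t(\e+\theta)^2/2}\,\mathsf E\big\|=o(1)
\quad\text{uniformly in }t\in[1,2],\ |\mathrm{Re}\,\theta|\le1 .
\end{equation}
By analytic perturbation theory, for $|\theta|\le1$ the operator
$\widetilde\T^1_\theta$ has a simple eigenvalue $e^{\Lambda(\theta)}$ with a rank one
projection $\Pi_\theta$. Both are holomorphic in $\theta$ and real for real $\theta$,
and
$$
\Lambda(\theta)=\tfrac12(\e+\theta)^2+o(1),\qquad\Pi_\theta=\mathsf E+o(1),\qquad
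\|\widetilde\T^1_\theta(1-\Pi_\theta)\|=o(1).
$$
Each $\widetilde\T^t_\theta$ commutes with $\Pi_\theta$. It acts on the range of
$\Pi_\theta$ by a scalar that is measurable and multiplicative in $t$, hence by
$e^{t\Lambda(\theta)}$. We set
\begin{equation}\label{const}
\kappa=\kappa_\eps=\Lambda(0),\qquad v=v_\eps=\nabla\Lambda(0),\qquad
\Sigma=\nabla^2\Lambda(0),\qquad\gamma=\E\,\Pi_01 .
\end{equation}
These tend to $\frac12$, $\e$, $\mathbf I$ and $1$. With $x'=vs+\Sigma^{1/2}x$ and
$y'=vt+\Sigma^{1/2}y$, the normalized propagator is
$$
X_{s,t}(x,y)=\gamma^{-1}\det\Sigma^{1/2}\;e^{\e\cdot(y'-x')-\kappa(t-s)}\,
G^\eps(s,x';t,y').
$$
Unless stated otherwise, positions and shifts now refer to this moving frame. The
kernel $X$ is stationary, and $X_{s,u}=\gamma X_{s,t}X_{t,u}$. For $1\le t-s\le T$
it is bounded by $\kk(y-x)$ and satisfies \eqref{hom}.

We shall often \emph{insert a gap}. This means bounding the propagator over a unit
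time interval by $\kk$, after which the factors on the two sides of the interval are
independent.

Let $\T^t_\theta=e^{-t(\kappa+v\cdot\theta')}\widetilde\T^t_{\theta'}$, where
$\theta'=\Sigma^{-1/2}\theta$. This is the operator defined as above with the kernel
$\gamma X_{0,t}(0,y)e^{\theta\cdot y}$.

\begin{lemma}\label{l_first}
For all $n,l\ge1$,
\begin{gather}
|\E X_{0,n}(0,y)-p_n(y)|\le Cn^{-1/2}\Phi_n(y),\label{llt}\\
\sup_{k\in\R^2}\big\|\T^{2l}_{ik}-\gamma^{-1}\T^l_{ik}\,\mathsf E\,\T^l_{ik}\big\|
\le Cl^{-1/2}.\label{defect}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{close} and \eqref{const} there are small constants $\theta_0\gg\theta_1>0$
such that, for $|\mathrm{Re}\,\theta|\le\theta_1$,
$$
\T^t_\theta=e^{t(\theta^2/2+O(|\theta|^3))}\Pi_{\theta'}+O(2^{-t})\ \text{ if }
|\mathrm{Im}\,\theta|\le\theta_0,\qquad
\|\T^t_\theta\|\le Ce^{-ct}\ \text{ otherwise.}
$$
Since $\Pi_\theta$ has rank one,
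$\Pi_\theta\mathsf E\Pi_\theta=(\E\,\Pi_\theta1)\Pi_\theta
=(\gamma+O(|\theta|))\Pi_\theta$. So the norm in \eqref{defect} is at most
$C|k|e^{-cl|k|^2}+Ce^{-cl}$, which proves \eqref{defect}.

For bounded $n$, \eqref{llt} follows from \eqref{aro}. For large $n$, take
$\theta=\xi+ik$ with $\xi$ real and $|\xi|=\rho/\sqrt n$. The Laplace transform of
$\E X_{0,n}(0,\cdot)$ at $\theta$ is $\gamma^{-1}\E\,\T^n_\theta1$. On
$|k|\le\theta_0$ it differs from $e^{n\theta^2/2}$ by $O(n^{-3/2})$ in $L^1(dk)$. For
$|k|>\theta_0$ we use
$$
|\E\,\T^n_\theta1|\le\|(\T^1_\theta)^*1\|\;\|\T^{n-2}_\theta\|\;\|\T^1_\theta1\| .
$$
The two outer factors are bounded in $L^2(dk)$, by \eqref{aro} and Plancherel's
theorem for $\mathcal H$-valued functions. So this region contributes $O(e^{-cn})$.
Fourier inversion, with $\xi$ in the direction of $y$, gives \eqref{llt}.
\end{proof}

\subsection{Resampling and cutting}

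Let $B_p(n)$ be the least number $B\ge1$ such that
$\|X_{0,t}(0,y)\|_p\le B\Phi_t(y)$ for all $1\le t\le n$ and all $y$. It is finite by
\eqref{aro}. We write $B(n)=B_4(n)$. If $F$ is a function of independent variables
and $F^{(j)}$ is obtained by resampling the $j$-th one, then Burkholder's inequality
gives, for $p\ge2$,
\begin{equation}\label{es}
\big\|F-\E[F\,|\,\text{variables outside }J]\big\|_p^2\le
C_p\sum_{j\in J}\|F-F^{(j)}\|_p^2 .
\end{equation}
We divide space-time into the boxes $(z+[0,1)^2)\times[i,i+1)$, $z\in\mathbb Z^2$,
$i\in\mathbb Z$.

\begin{lemma}\label{l_res}
Let $F=\iint\mu(dx)X_{0,n}(x,y)\mu'(dy)$, where $n\ge1$ and $\mu,\mu'$ are finite
positive measures. For a Borel set $S$, let $\cF^S$ be generated by the points
outside $S$. Then
$$
\|F-\E[F\,|\,\cF^S]\|_4^2\le CB(n)^4\sum(\mu*\Phi_{i\vee1})(z)^2\,
(\mu'*\Phi_{(n-i)\vee1})(z)^2,
$$
where the sum is over the boxes that meet $S$ and have $-1\le i\le n+1$.
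\end{lemma}

\begin{proof}
Resample the part of $S$ in one box. Choose an interval $[s,t]\subset[0,n]$ of length
between $1$ and $8$ that contains $[i-1,i+2]\cap[0,n]$, such that each of $s$ and
$n-t$ is either zero or at least one. The propagators before $s$ and after $t$ are
unchanged and independent. By \eqref{es} it suffices to prove the deterministic bound
\begin{equation}\label{box}
|X_{s,t}-X'_{s,t}|(w,w')\le\kk(w-z)\,\kk(w'-z).
\end{equation}
The two coefficients agree outside a cylinder of bounded radius around $z$. Let $w$ be
at distance at least one from it. As a function of the final point, the difference of
the fundamental solutions is at most $\kk(w-z)$ in the cylinder, by \eqref{aro}.
Outside, it solves the homogeneous equation with zero initial data, so the same bound
holds there by the maximum principle. For every $w$ the difference is also at most
$\kk(w'-w)$. The geometric mean of the two bounds gives \eqref{box}, the exponential
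factor in $X$ being absorbed by the Gaussians.
\end{proof}

The next lemma removes the correlation across a given time. Its error is a negative
power of the length of the interval, so that it can be summed over the scales.

\begin{lemma}\label{l_cut}
Let $\omega^-$ and $\omega^+$ be independent copies of $\omega$ that coincide with
$\omega$ before and after time $0$, respectively. If $n,n'\ge1$ and
$T^{-1}\le n'/n\le T$, then, with $B=B(n+n')$,
$$
\big\|\big(X_{-n,n'}[\omega]-X_{-n,0}[\omega^-]X_{0,n'}[\omega^+]\big)(x,y)\big\|_4
\le C_TB^4\,n^{-9/8}\,e^{-|x-y|/\sqrt{n+n'}}.
$$
\end{lemma}

\begin{proof}
Call the two terms $F$ and $\tilde F$. Their norms are at most $CB^2\Phi_{n+n'}(y-x)$.
Taking a geometric mean, we see that it is enough to prove
$\|F-\tilde F\|_4\le CB^4n^{-5/4}$ for large $n$.

Let $l=\sqrt n$, let $S$ be the slab $|t|\le l+\delta$, and let $\cF^S$ be generated
by the points of $\omega$ outside $S$. Lemma \ref{l_res} gives
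$\|F-\E[F|\cF^S]\|_4^2\le CB^4ln^{-3}$. Its proof applies also to $\tilde F$, with
$B^8$ in place of $B^4$. Indeed, we resample a box in both $\omega^\pm$, keep the
endpoints $s,t$ at distance at least one from $0$, and bound a propagator that crosses
time $0$ by $CB^2\Phi$. So both $F$ and $\tilde F$ are within $CB^4n^{-5/4}$ of their
conditional expectations.

Now fix the points outside $S$. Then $X_{-n,-l}(x,w)$ depends only on the points with
times within $\delta$ of $-l$. It therefore equals $U_w\circ\tau_{w,-l}$ for some
$U_w\in\mathcal H$. Likewise $X_{l,n'}(w,y)=V_w\circ\tau_{w,l}$. Taking the Fourier
transform in $w$, we obtain
$$
\E[F-\tilde F\,|\,\cF^S]=\frac{\gamma}{(2\pi)^2}\int\big\langle\hat U(k),
\big(\T^{2l}_{ik}-\gamma^{-1}\T^l_{ik}\mathsf E\,\T^l_{ik}\big)\hat V(k)
\big\rangle_{\mathcal H}\,dk .
$$
The projection $\mathsf E$ appears because the two factors of $\tilde F$ are
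independent. By \eqref{defect} and Plancherel's theorem this is at most
$Cl^{-1/2}\|U\|\,\|V\|$, with norms in $L^2(\R^2;\mathcal H)$. The random variables
$\|U\|$ and $\|V\|$ are independent. The $L^4(\Omega)$ norm of the first is at most
$(\int\|X_{-n,-l}(x,w)\|_4^2\,dw)^{1/2}\le CBn^{-1/2}$, and similarly for the second.
This gives $CB^2n^{-5/4}$.
\end{proof}

\subsection{Cumulants}

For $1\le h\le4$ let $K^h_n(\mathbf x,\mathbf y)$ be the joint cumulant of the $h$
random variables $nX_{0,n}(\sqrt n\,x_i,\sqrt n\,y_i)$. It is invariant under a common
translation of its $2h$ arguments. We regard it as a function on the group
$\mathbb G_h=\R^{4h}/\R^2$, with the Lebesgue measure in the coordinates $x_1=0$. The
diameter of the set $\{x_i,y_i\}$ is a norm on $\mathbb G_h$. We put
$$
\|K\|=\|e^{\diam}K\|_{L^2(\mathbb G_h)},\qquad
\cN(n)=\|K^1_n-p_1\|+\sum_{h=2}^4\|K^h_n\| .
$$
We shall use the following consequence of the definition:
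\begin{equation}\label{hs}
\begin{array}{c}
\text{on a product of $2h$ unit squares, the Hilbert--Schmidt norm of $K$}\\
\text{is at most $C\|K\|e^{-\diam}$, with $\diam$ evaluated at their centres.}
\end{array}
\end{equation}
Let $Q^h_n=\E X_{0,n}^{\otimes h}$, an operator on $L^2(\R^{2h})$. After rescaling, it
is the sum over the partitions $\pi$ of $\{1,\dots,h\}$ of the kernels
$K_\pi=\bigotimes_{I\in\pi}K_n^{|I|}$. By \eqref{hs} and the Schur test, if
$\cN(n)\le1$, then
\begin{equation}\label{op}
\big\|e^\varphi(Q_n^h-P_n^{\otimes h})e^{-\varphi}\big\|_{L^2\to L^2}\le C\cN(n)
\quad\text{whenever }|\nabla\varphi|\le\frac1{4\sqrt n}.
\end{equation}

\begin{lemma}\label{l_clu}
For $2\le h\le4$ and $n\ge1$ we have $|K_n^h|\le CB(n)^5e^{-3\diam}$.
\end{lemma}

\begin{proof}
Let $D=\diam(\mathbf x,\mathbf y)$. If $D$ is bounded, or if $|x_i-y_i|\ge D/50$ for
some $i$, the claim follows from H\"older's inequality. Otherwise the $x_i$ split into
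two groups at distance at least $D/6$ from each other. Replace the $i$-th variable by
its conditional expectation given the points in the tube
$\{|z-\sqrt n\,x_i|\le\sqrt nD/16\}$. The two groups become independent, and the
cumulant vanishes.

Outside the tube, $z$ is at distance at least $\sqrt nD/32$ from both endpoints.
Moreover,
$$
\sum_{1\le j\le n}\ \sum_{|z|\ge\sqrt nD/32}\Phi_j(z)^2
\le C\sum_{1\le j\le n}j^{-1}e^{-\rho D\sqrt{n/j}/32}\le Ce^{-\rho D/32}.
$$
By Lemma \ref{l_res}, each replacement changes the rescaled variable by at most
$CB(n)^2e^{-\rho D/64}$ in $L^4(\Omega)$. Since $\rho/64>3$, the claim follows.
\end{proof}

Conversely, smallness of the cumulants controls $B(n)$, up to a small power of $n$.
For a function $f$ on $\R^8$ we set
$|f|_n=n^2\|e^{|\mathbf x|/(4\sqrt n)}f\|_{L^2}$.

\begin{lemma}\label{l_smo}
For every $\eta>0$ there is $\eta_0\in(0,1)$ with the following property. Suppose
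that $n_*\ge4$ and $\cN(t)\le\eta_0$ for all $1\le t\le n_*$. Then for every $T$, all
$1\le n\le t\le Tn_*$ and all $f\ge0$,
\begin{equation}\label{smo}
|fQ_t^4|_t+|Q_t^4f|_t\le C_{T,\eta}\,(t/n)^\eta\,|f|_n,\qquad
B(t)\le C_{T,\eta}\,t^\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $Q=Q^4$, and let $\mathsf K$ be the convolution with $\kk^{\otimes4}$. Inserting
a gap gives $Q_{s+s'+1}\le Q_s\mathsf KQ_{s'}$. Also $|f\mathsf K|_n\le C|f|_n$.
Bounded values of $t$ are covered by \eqref{aro}.

Let $L\ge4$ and $n'=Ln\le n_*$. By Young's and the Cauchy--Schwarz inequalities,
$$
|fP_{n'}^{\otimes4}|_{n'}\le C\|e^{|\mathbf x|/(4\sqrt{n'})}f\|_{L^1}\le C|f|_n .
$$
By \eqref{op}, $|f(Q_{n'}-P^{\otimes 4}_{n'})|_{n'}\le CL^2\eta_0|f|_n$. With
$\eta_0=L^{-2}$ we get $|f\mathsf KQ_{n'}|_{n'}\le C_1|f|_n$, where $C_1$ does not
depend on $L$. Fix $L$ so that $C_1\le L^\eta$.

Now divide $[0,t]$, with unit gaps, into intervals of lengths $Ln,L^2n,\dots,L^jn$,
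where $j\ge0$ is maximal subject to $L^jn\le\min(t/4,n_*)$ (or $j=0$), followed by at
most $C_T$ intervals of lengths in $[1,n_*]$. The first $j$ intervals cost
$C_1^j\le(t/n)^\eta$. Passing from $|\cdot|_{L^jn}$ to $|\cdot|_t$ costs
$C_{T,\eta}$, and so do the remaining intervals, by \eqref{op}. This proves the bound
for $fQ_t$. The bound for $Q_tf$ is symmetric.

Finally, $\|X_{0,t}(x,y)\|_4^4=Q_t(\mathbf x,\mathbf y)$, where all $x_i=x$ and all
$y_i=y$. This is at most $(\mathsf KQ_s)^k\mathsf K(\mathbf x,\mathbf y)$ with
$s=(t-k-1)/k$. We apply the first bound, with $n=1$ and $f=\kk^{\otimes4}$, to the two
outer factors $Q_s$, and \eqref{op} to the others. This gives
$$
Q_t(\mathbf x,\mathbf y)\le C_{k,\eta}\,s^{2\eta-4}\,
e^{-|\mathbf x-\mathbf y|/(4\sqrt s)}.
$$
It remains to fix $k\ge T$ so large that the exponent is at least
$4\rho|x-y|/\sqrt t$.
\end{proof}

\section{Polynomial time intervals}

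In this section $A$ is an arbitrary fixed number and $n\le\eps^{-A}$. On such
intervals the noise is still small, and we compute its variance.

\begin{lemma}\label{l_poly}
For every $p<\infty$, uniformly in $1\le n\le\eps^{-A}$ and $y$,
$$
\|X_{0,n}(0,y)-p_n(y)\|_p\le o(1)\,\Phi_n(y),\qquad \cN(n)=o(1).
$$
\end{lemma}

\begin{proof}
For bounded $n$ the first bound is \eqref{hom}. Let $n\ge12$, $p\ge2$,
$F=X_{0,n}(0,y)$ and $B=B_p(n-1)$.

Resample all points before time $3$. By \eqref{hom}, this changes $X_{0,4}$ by at most
$o(1)\kk$ in $L^p$. Inserting the gap $[4,5]$, we see that $F$ changes by at most
$o(1)B\Phi_n(y)$. The same holds for the points after time $n-3$.

Divide the remaining slab into cells of size $\eps\times\eps\times\eps^2$ (in the
fixed frame), and resample a cell located at $(z,t)$. If $u$ solves \eqref{eq} with
the new coefficient $a'$ and $u_-$ solves the backward equation with the old
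coefficient $a$, then
\begin{equation}\label{duh}
\frac d{ds}\int u\,u_-\,dx=-\int\nabla u_-\cdot(a'-a)\nabla u\,dx .
\end{equation}
We apply this to the fundamental solutions with poles at times $t-1$ and $t+1$. The
function $a'-a$ is supported in a rescaled copy of $\mathcal C$, of volume $C\eps^4$.
Using \eqref{lip} with $R=1/(2\eps)$, and \eqref{aro}, we obtain
$$
\|(X_{t-1,t+1}-X'_{t-1,t+1})(w,w')\|_p\le\eps^4\,\kk(w-z)\,\kk(w'-z).
$$
After inserting a gap on each side, we find that $F$ changes by at most
$C\eps^4B^2\Phi_t(z)\Phi_{n-t}(y-z)$ in $L^p$. There are $O(\eps^{-4})$ cells per unit
volume. So the sum in \eqref{es} is at most
$$
C\eps^4B^4\int_3^{n-3}(\Phi_t^2*\Phi_{n-t}^2)(y)\,dt\le
C\eps^4B^4\log n\;\Phi_n(y)^2 .
$$
Altogether, $\|F-\E F\|_p\le o(1)B^2\Phi_n(y)$, uniformly in $n\le\eps^{-A}$.

By \eqref{llt} we have $\E F\le C\Phi_n(y)$, so induction on the integer part of $n$
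shows that $B_p(n)$ stays bounded. The first claim now follows from \eqref{llt} for
large $n$ and from \eqref{hom} for bounded $n$. It implies that $K^h_n=o(1)$ uniformly
for $h\ge2$. Together with Lemma \ref{l_clu} this gives $\cN(n)=o(1)$.
\end{proof}

For $s,t>0$, let $\mu_{s,t}$ be the Gaussian density on $\mathbb G_h$ given by
$$
\mu_{s,t}(\mathbf x,\mathbf y)=\int\prod_{i=1}^hp_s(x_i-z)\,p_t(y_i-z)\,dz .
$$
For $h=2$ we put $\cK=\int_0^1\mu_{s,1-s}\,ds$. This is the covariance produced by an
additive white noise. We fix $0\le\phi_0\in C_c^\infty(\R^2)$, $\phi_0\not\equiv0$,
and define
$$
\ell(K)=\frac{\langle\phi_0^{\otimes2},K\phi_0^{\otimes2}\rangle}
{\langle\phi_0^{\otimes2},\cK\phi_0^{\otimes2}\rangle}.
$$
The denominator equals $\int_0^1\int(P_s\phi_0)^2(P_{1-s}\phi_0)^2\,dz\,ds$.

\begin{lemma}\label{l_var}
Uniformly in $\eps^{-5}\le n\le\eps^{-A}$, we have
$\ell(K_n^2)=\eps^4(\sigma^2+o(1))$.
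\end{lemma}

\begin{proof}
Let $\phi_n=\phi_0(\cdot/\sqrt n)$ and
$F=n^{-1}\langle\phi_n,X_{0,n}\phi_n\rangle$, so that the numerator of $\ell(K^2_n)$
is $\Var F$. Let $D_{z,t,m}F$ be the change of $F$ when a point with mark $m$ is added
at $(z,t)$. The variance formula for Poisson functionals \cite{LP} reads
$$
\Var F=\eps^{-4}\det\Sigma^{1/2}\int\E\big\{(\E[D_{z,t,m}F\,|\,\cF_{<t}])^2\big\}\,
dz\,dt\,\nu(dm).
$$
The times $t<3$ contribute $\Var\E[F|\cF_{<3}]$, and the times $t>n-3$ contribute
$\E\Var(F|\cF_{<n-3})$. By Lemmas \ref{l_res} and \ref{l_poly}, both are
$O(1/n)=o(\eps^4)$.

Let $3\le t\le n-3$, and use coordinates $(x,s)$ of the fixed frame centred at the
added point. The functions
$$
u=e^{\kappa s-\e\cdot x}\,\phi_nX_{0,t+s},\qquad
u_-=e^{-\kappa s+\e\cdot x}\,X_{t+s,n}\phi_n
$$
solve \eqref{eq} and the backward equation. Put $\alpha=(P_{t/n}\phi_0)(z/\sqrt n)$
and $\alpha_-=(P_{1-t/n}\phi_0)(z/\sqrt n)$. By Lemma \ref{l_poly}, on the cylinder
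$|x|,|s|<1$ and in every $L^p(\Omega)$,
$$
u=\alpha e^{s/2-\e\cdot x}+o(1),\qquad u_-=\alpha_-e^{-s/2+\e\cdot x}+o(1),
$$
and both functions are $O(e^{-|z|/\sqrt n})$. Let $\chi$ now be centred at the added
point. Apply \eqref{lip} with $R=r/\eps$ to the solution
$u-\alpha+\alpha(\e\cdot x+\eps\chi(x/\eps,s/\eps^2))$. Its quadratic mean on the
cylinder of radius $r$ is $O(r^2)+o(1)$ in probability. Letting $\eps\to0$ and then
$r\to0$, we obtain
$$
\big\|(\nabla u)(\eps\,\cdot,\eps^2\,\cdot)+\alpha(\e+\nabla\chi)
\big\|_{L^2(\mathcal C)}\longrightarrow0
$$
in probability. The convergence also holds in every $L^p(\Omega)$, since all moments
are bounded by \eqref{lip}. In the same way, $\nabla u_-$ is close to
$\alpha_-(\e+\nabla\chi_-)$.

Adding the point changes $u$ by the solution of the equation for $\psi$, with
$\nabla u$ in place of $\e+\nabla\chi$. So \eqref{duh} and the energy estimate give
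$$
n\eps^{-4}D_{z,t,m}F=\alpha\alpha_-\,\Xi_m\circ\tau_{z,t}+o(1)
\quad\text{in }L^2(\Omega).
$$
This is uniform in $(z,t,m)$, and the left side has norm at most
$Ce^{-|z|/\sqrt n}$. We insert it in the variance formula, rescale $t$ by $n$ and $z$
by $\sqrt n$, and use dominated convergence.
\end{proof}

\section{Renormalization}

\subsection{The change of scale}

Let $M\ge64$ be an integer. Consider a product of $M$ independent random kernels, each
with the cumulants $K^1,\dots,K^4$. Expand its $h$-th moment, and group the terms
according to the partition generated by $\pi_1,\dots,\pi_M$. We find that its $h$-th
cumulant is
\begin{equation}\label{diag}
\sum K_{\pi_1}K_{\pi_2}\cdots K_{\pi_M},
\end{equation}
where the sum is over the $M$-tuples of partitions of $\{1,\dots,h\}$ that together
connect all the indices. Let $\cS K=M^hK(\sqrt M\,\cdot)$. For
$\bK=(K^2,K^3,K^4)$, we define $\cR^h(\bK)$ as the image of \eqref{diag} under $\cS$,
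with $K^1=p_1$. We write $\cR=(\cR^2,\cR^3,\cR^4)$ and $\|\bK\|=\sum\|K^h\|$. Note
that $\cR^2$ depends only on $K^2$.

Each term of \eqref{diag} is a bounded multilinear function of its factors. Indeed,
split all variables into unit squares and use \eqref{hs}. The Hilbert--Schmidt norm is
multiplicative for tensor products and submultiplicative for compositions. By
connectedness, the sum of the diameters of the factors dominates the diameter of the
set of all variables, including the intermediate ones. Summing over the intermediate
squares leaves the decay $C_Me^{-\diam/2}$, which $\cS$ improves to
$C_Me^{-4\diam}$. Therefore
\begin{equation}\label{multi}
\big\|e^{\diam}\,\cS(K_{\pi_1}\cdots K_{\pi_M})\big\|\le
C_M\prod_{j=1}^M\prod_{I\in\pi_j}\|K^{|I|}\| .
\end{equation}
So $\cR$ is a polynomial map. Its linear part is
$$
L_hK^h=\cS\sum_{j=0}^{M-1}\mu_{j,M-1-j}*K^h,
$$
with the convolution on $\mathbb G_h$. For $j=0$ and $j=M-1$ the Gaussian measure
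$\mu$ is degenerate. Let $g(K)=\int_{\mathbb G_2}K$.

\begin{lemma}\label{l_lin}
We have $L_2\cK=\cK$, $g(\cK)=1$ and $g(L_2K)=g(K)$. If $M$ is large, then
$\|L_hK\|\le\frac14\|K\|$ for $h=3,4$, and also for $h=2$ when $g(K)=0$. The quadratic
part of $g(\cR^2)$ takes at $\cK$ the value $b=(4\pi)^{-1}\log M$.
\end{lemma}

\begin{proof}
The first assertions follow from $\mu_{s,t}*\mu_{s',t'}=\mu_{s+s',t+t'}$ and from
scaling, since $\mathbb G_2$ has dimension $6$.

In the rest of the proof, constants do not depend on $M$. We have
$\|\cS F\|=M^{1/2}\|e^{\diam/\sqrt M}F\|_{L^2}$. For $s\le t\le4M$,
$$
e^{\diam/\sqrt M}\mu_{s,t}\le C\mu_{2s,2t},\quad
|\nabla\mu_{s,t}|\le Cs^{-1/2}\mu_{2s,2t},\quad
\|\mu_{s,t}\|_{L^2}^2=\int p_{2s}^h\,p_{2t}^h\le Cs^{1-h}t^{-h}.
$$
Also $\|(1+\diam)e^{\diam/2}K\|_{L^1}\le C\|K\|$. By symmetry it suffices to treat the
terms of $L_h$ with $j\le(M-1)/2$. For $j\ge1$, Young's inequality bounds the $j$-th
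term by $C(jM)^{-(h-1)/2}\|K\|$. If $K$ has integral zero, we write
$\mu*K=\int(\mu(\cdot-u)-\mu)K(u)\,du$ and gain a further factor $j^{-1/2}$. For $j=0$
the convolution acts only on $\mathbf y$. Young's inequality in that variable gives
$CM^{(1-h)/2}\|K\|$. In all the cases considered, the sum over $j$ is at most
$CM^{-1/2}\log M\,\|K\|$.

In the quadratic term at $\cK$, two heat kernels meet at times $s<t$ that lie in
different unit subintervals of $[0,M]$. Its integral is therefore
$$
\frac1M\iint\Big(\int p_{t-s}^2\Big)ds\,dt=\frac1{4\pi M}\sum_{d=1}^{M-1}(M-d)
\int_0^1\!\!\int_0^1\frac{ds\,dt}{d+t-s}=\frac{\log M}{4\pi}. \qedhere
$$
\end{proof}

We fix such an $M$, and allow constants to depend on it from now on. To $\bK$ we attach
the numbers
$$
g=g(K^2),\qquad\ell=\ell(K^2),\qquad r=\|K^2-g\cK\|+\|K^3\|+\|K^4\| .
$$
Then $|\ell-g|\le Cr$. If $\|\bK\|\le1$ and $\|\bK'-\cR(\bK)\|\le\zeta$, then Lemma
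\ref{l_lin} and \eqref{multi} give
\begin{equation}\label{step}
\begin{gathered}
r'\le\tfrac14r+C_0\big((|g|+r)^2+\zeta\big),\\
|g'-g-bg^2|\le C_0\big(r(|g|+r)+|g|^3+\zeta\big).
\end{gathered}
\end{equation}
Call $\bK$ \emph{regular} if $g>0$ and $r\le16C_0g^2$. By \eqref{step} there is
$\bar g>0$ with the following property. If $\bK$ is regular, $g\le\bar g$ and
$\zeta\le g^3$, then $\bK'$ is regular and
\begin{equation}\label{flow}
g\le g'\le\tfrac32g,\qquad\Big|\frac1{g'}-\frac1g+b\Big|\le Cg\le\frac b2 .
\end{equation}

\subsection{The critical time}

Let $\bK_n=(K_n^2,K_n^3,K_n^4)$, and write $g(n)$, $\ell(n)$, $r(n)$ for the
corresponding numbers.

\begin{lemma}\label{l_rg}
If $\eta$ is small enough, $n\ge4$, and $\cN(t)\le\eta_0(\eta)$ for $1\le t\le n$,
then
$$
\|\bK_{Mn}-\cR(\bK_n)\|\le Cn^{-1/30}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l_smo}, $B(Mn)\le Cn^\eta$. Apply Lemma \ref{l_cut} successively at the
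times $(M-1)n,\dots,2n,n$. Each error is independent of the factors to its right, so
Minkowski's inequality applies. We obtain a coupling in which $X_{0,Mn}(x,y)$ differs
from a product of $M$ independent copies of $X_{0,n}$ by at most $Cn^{C\eta-9/8}$ in
$L^4$. The $L^4$ norms of both are at most $Cn^{C\eta-1}$.

Let $\Delta$ be the difference of the rescaled cumulants of order $h\ge2$. Then
$|\Delta|\le Cn^{C\eta-1/8}$. By Lemma \ref{l_clu} and \eqref{multi}, also
$\|e^{\diam}\Delta\|\le Cn^{C\eta}$. Splitting $\mathbb G_h$ at $\diam=D$ gives
$$
\|\Delta\|\le Cn^{C\eta}\big(n^{-1/8}e^{2D}+e^{-D}\big),
$$
and we take $e^D=n^{1/24}$. Finally, by \eqref{llt} and \eqref{multi}, replacing
$K^1_n$ by $p_1$ in \eqref{diag} costs $Cn^{-1/2}$.
\end{proof}

We fix such an $\eta\le10^{-3}$ and the corresponding $\eta_0$. Then we fix a small
$g_*\le\bar g/3$ such that every regular $\bK$ with $g\le3g_*$ satisfies
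$\|\bK\|\le\eta_0/2$ and
\begin{equation}\label{ellg}
|\ell(L_2^kK^2)-g|\le g/4\qquad\text{for all }k\ge0 .
\end{equation}
This is possible by Lemma \ref{l_lin}. One more smallness condition on $g_*$ appears
in Lemma \ref{l_match}. Put $n_0=\eps^{-400}$, $n_1=n_0\eps^{-10\log_2M}$, and
$$
N=\inf\{n\ge n_1:\ \ell(n)\ge g_*\}.
$$

\begin{lemma}\label{l_time}
The time $N$ is finite, $\ell(N)=g_*$, and $\eps^4\log N\to4\pi/\sigma^2$. For
$1\le n\le N$ we have $\cN(n)\le\eta_0$. For $n_1\le n\le N$ the triple $\bK_n$ is
regular, $g(n)\le2g_*$, and
\begin{equation}\label{gn}
g(n)\le\frac C{1+\log(N/n)},\qquad
\frac1{g(n)}=\frac{1+o(1)}{\eps^4\sigma^2}-\frac{\log n}{4\pi}.
\end{equation}
\end{lemma}

\begin{proof}
For $n_0\le n\le Mn_1$, Lemmas \ref{l_poly} and \ref{l_var} give $\cN(n)=o(1)$ and
$\ell(n)=\eps^4(\sigma^2+o(1))$. By Lemma \ref{l_rg}, \eqref{step} holds there with
$\zeta\le\eps^{13}$. Since $|g|\le\ell+Cr$, it gives
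$r(Mn)\le\frac12r(n)+3C_0\ell(n)^2$. Iterating this from $n_0$, we find, for
$n_1\le n\le Mn_1$,
$$
r(n)\le\eps^9+7C_0\eps^8\sigma^4,\qquad g(n)=\eps^4(\sigma^2+o(1)).
$$
By {\bf H3}, these $\bK_n$ are regular.

We continue by induction over the intervals $[M^jn_1,M^{j+1}n_1]$. Let $n\le N$.
Suppose that $\cN\le\eta_0$ up to time $n/M$, and that $\bK_{n/M}$ is regular with
$\eps^4\sigma^2/2\le g\le2g_*$. Lemma \ref{l_rg} applies, and its error is at most
$g^3$. So $\bK_n$ is regular, \eqref{flow} holds, and $g(n)\le3g_*$. The function
$\ell(\cdot)$ is continuous by \eqref{aro} and dominated convergence, so
$\ell(n)\le g_*$. Now \eqref{ellg} gives $g(n)\le2g_*$, and \eqref{llt} gives
$\cN(n)\le\eta_0$. This completes the induction.

At each step $1/g$ decreases by at least $b/2$. Hence $N<\infty$, $\ell(N)=g_*$, and
the first bound in \eqref{gn} holds. For the same reason, the sum of the values of $g$
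along a sequence $n,n/M,n/M^2,\dots$ in $[n_1,N]$ is $O(\log\frac1\eps)$. Summing
\eqref{flow} along this sequence gives the second formula in \eqref{gn}. At $n=N$ that
formula gives the asymptotics of $\log N$.
\end{proof}

\subsection{Comparison with the mollified equation}

By fact (ii) of Section \ref{s_shf}, there is $\vartheta_*$ such that the covariance
of $\cZ^{\vartheta_*}_{0,1}$ has $\ell=g_*$. Let $Y$ be the propagator of \eqref{she}
with $\vartheta=\vartheta_*$. We mark with a tilde its rescaled cumulants, its moment
operators and the associated numbers. Its mean is the heat kernel and its increments
are independent, so $\tilde\bK_{Mt}=\cR(\tilde\bK_t)$ exactly.

\begin{lemma}\label{l_ref}
For each fixed $t\in(0,1]$ and all small $\eps$, the triple $\tilde\bK_t$ is regular,
$\tilde g(t)\le2g_*$, and $\tilde g(t)\le C/(1+|\log t|)$.
\end{lemma}

\begin{proof}
Let $t_0=M^{-J}t\in[\eps^2,M\eps^2)$, and rescale the time $t_0$ to one. The spatial
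covariance $R$ of the noise is then bounded, has bounded support, and has integral
one. By the Feynman--Kac formula,
$$
\tilde K^h_{t_0}=\prod_ip_1(y_i-x_i)\ \mathbf E\sum_{\Gamma}\prod_{\{i,j\}\in\Gamma}
\Big(e^{\beta^2\int_0^1R(W^i_s-W^j_s)ds}-1\Big).
$$
Here the $W^i$ are independent Brownian bridges from $x_i$ to $y_i$, and $\Gamma$ runs
over the connected graphs on $\{1,\dots,h\}$. Each factor is $O(\beta^2)$, and it
vanishes unless the two bridges come within a bounded distance. Hence
$\|\tilde\bK_{t_0}\|\le C\beta^2$ and $\tilde g(t_0)=\beta^2+O(\beta^4)$.

By \eqref{step} and induction, during the next $\lceil1/\beta\rceil$ steps we have
$\tilde g=\beta^2(1+O(\beta))$ and $\tilde r'\le\frac12\tilde r+2C_0\tilde g^2$. At the
end of these steps the triple is regular. Their number is $o(J)$. From then on the
triple stays regular, and \eqref{flow} holds, as long as $\tilde g\le2g_*$.

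Suppose that $\tilde g$ first exceeds $2g_*$ at a time $s=M^{-k}t$, $k\ge0$. Since
$\tilde K^2\ge0$, all terms of \eqref{diag} with $h=2$ are nonnegative. So
$\tilde K^2_t\ge L_2^k\tilde K^2_s$, and \eqref{ellg} gives
$\tilde\ell(t)\ge\frac32g_*$. But $\lim\tilde\ell(t)\le g_*$, by facts (ii) and (iii).
This contradiction proves the first two claims. The last one follows from
\eqref{flow}, applied along the times $M^jt\le1$.
\end{proof}

From now on we measure time in units of $N$. That is, we set
$$
\cX_{s,t}(x,y)=NX_{Ns,Nt}(\sqrt Nx,\sqrt Ny),\qquad Q^h_t=\E\cX_{0,t}^{\otimes h}.
$$
By Lemmas \ref{l_time} and \ref{l_smo}, $B(TN)\le C_TN^\eta$ for every $T$. Hence
Lemma \ref{l_cut} and the Schur test give, for fixed $t,t'>0$ and $h\le4$,
\begin{equation}\label{semi}
\|Q^h_{t+t'}-Q^h_tQ^h_{t'}\|_{L^2\to L^2}\longrightarrow0 .
\end{equation}

\begin{lemma}\label{l_match}
If $g_*$ is small enough, then $\|Q^2_t-\tilde Q^2_t\|_{L^2\to L^2}\to0$ for every
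$t\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\Delta_j=K^2_{NM^{-j}}-\tilde K^2_{M^{-j}}$ for $j\ge0$, and put
$$
u_j=\limsup_{\eps\to0}|g(\Delta_j)|,\qquad
w_j=\limsup_{\eps\to0}\|\Delta_j-g(\Delta_j)\cK\| .
$$
Both sequences are bounded. All the kernels involved have norm $O(g_*)$, and on such
kernels the nonlinear part of $\cR^2$ has Lipschitz constant $O(g_*)$. Lemmas
\ref{l_lin} and \ref{l_rg} therefore give
$$
w_j\le\tfrac14w_{j+1}+Cg_*(u_{j+1}+w_{j+1}),\qquad
u_{j+1}\le u_j+Cg_*(u_{j+1}+w_{j+1}).
$$
Since $\ell(\Delta_0)\to0$, we also have $u_0\le Cw_0$. Let $U=\sup2^{-j}u_j$ and
$W=\sup2^{-j}w_j$. The first inequality gives $W\le Cg_*U$. The other two give
$U\le\max\{CW,\frac12U+Cg_*(U+W)\}$. For small $g_*$ this forces $U=W=0$.

Together with \eqref{llt}, this proves the lemma for $t=M^{-j}$. By \eqref{semi} it
holds for the multiples of $M^{-j}$. A general $t$ is such a multiple plus some
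$t'\in[M^{-j},2M^{-j})$. By \eqref{op}, \eqref{gn} and Lemma \ref{l_ref}, both
$Q^2_{t'}$ and $\tilde Q^2_{t'}$ are eventually within $C/j$ of $P_{t'}^{\otimes2}$. By
\eqref{op}, the norms of $Q^2_{t-t'}$ and $\tilde Q^2_{t-t'}$ are eventually bounded by
a constant independent of $j$. So by \eqref{semi} the upper limit of the norm in the
statement is at most $C/j$, for every large $j$.
\end{proof}

\section{Main results}\label{s_main}

Let $\kappa_\eps$ and $v_\eps$ be given by \eqref{const}, and put
$N_\eps=e^{-\vartheta_*}N$. For $n\ge1$ and $s<t$, define a random measure on $\R^4$ by
$$
\cZ^{\eps,n}_{s,t}(dx,dy)=n\,e^{\e\cdot(y_t-x_s)-\kappa_\eps n(t-s)}\,
G^\eps(ns,x_s;nt,y_t)\,dx\,dy,
$$
where $x_s=nsv_\eps+\sqrt n\,x$ and $y_t=ntv_\eps+\sqrt n\,y$.

\begin{thm}\label{t1}
Assume {\bf H1}--{\bf H3}. Then $\kappa_\eps\to\frac12$, $v_\eps\to\e$, and
$$
\lim_{\eps\to0}\eps^4\log N_\eps=\frac{4\pi}{\sigma^2},
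$$
with $\sigma$ defined in \eqref{sigma}. For every $\vartheta\in\R$ and
$n=e^\vartheta N_\eps$, the measures $\cZ^{\eps,n}_{s,t}$ converge in law to the
critical stochastic heat flow $\cZ^\vartheta_{s,t}$. The convergence holds in the vague
topology, jointly for any finite set of pairs $s<t$.
\end{thm}

\begin{proof}
The statements about the constants have been proved above. By fact (iii) we may take
$n=N$ and $\vartheta=\vartheta_*$. Since $\Sigma\to\mathbf I$ and $\gamma\to1$, the
first moment bound \eqref{llt} allows us to replace $\cZ^{\eps,N}$ by $\cX$. It also
shows that product test functions suffice. So let $O$ be a finite vector with the
components $O_i=\langle\phi_i,\cX_{s_i,t_i}\psi_i\rangle$, where
$0\le\phi_i,\psi_i\in C_c^\infty(\R^2)$. Let $\tilde O$ be the same vector for $Y$,
which we take independent of everything else. By fact (i), it is enough to show that
$\E f(O)-\E f(\tilde O)\to0$ for every $f\in C_b^3$.

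Fix a small $\tau>0$. Choose a partition $u_0<\dots<u_J$ of $[\min s_i,\max t_i]$ that
contains all $s_i$ and $t_i$ and has steps in $[\tau,2\tau]$. We let $\eps\to0$ first.
The constants $C$ below do not depend on $\tau$.

\emph{Step 1. Independent blocks.} Take independent copies $\omega'_j$, $\omega''_j$ of
$\omega$, $0\le j\le J$. Let $\omega^{j,k}$ coincide with $\omega'_j$ before time
$Nu_j$, with $\omega$ between $Nu_j$ and $Nu_k$, and with $\omega''_k$ afterwards. The
kernels $X_j=\cX_{u_{j-1},u_j}[\omega^{j-1,j}]$ are independent.

Let $s_i=u_j$ and $t_i=u_k$. Apply Lemma \ref{l_res} with $S$ the complement of the
corresponding slab. It shows that replacing $\omega$ by $\omega^{j,k}$ changes $O_i$ by
$O(N^{2\eta-1/2})$ in $L^2$. Next, apply Lemma \ref{l_cut} successively at
$u_{k-1},\dots,u_{j+1}$. Each error kernel $\mathcal E$ is independent of the blocks to
its right. By the Schur test, $\E\,\mathcal E^{\otimes2}$ tends to zero in operator
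norm, while the operators $\E X_l^{\otimes2}$ are bounded by \eqref{op}. Hence
$$
O_i-\langle\phi_i,X_{j+1}\cdots X_k\psi_i\rangle\longrightarrow0
\quad\text{in }L^2(\Omega).
$$
For $\tilde O$ the corresponding identity, with $Y_j=Y_{u_{j-1},u_j}$, is exact.

\emph{Step 2. The influence of one block.} Consider the vector built from the blocks
$X_1,\dots,X_{j-1},Z,Y_{j+1},\dots,Y_J$, where $Z$ is $X_j$ or $Y_j$. Each component
either does not involve $Z$, or has the form $\langle L_i,ZR_i\rangle$. Here $L_i$ is
$\phi_i$ multiplied by blocks $X$, and $R_i$ is $\psi_i$ multiplied by blocks $Y$. Let
$D=Z-\E Z$. We claim that
\begin{equation}\label{infl}
\limsup_{\eps\to0}\E\langle L_i,DR_i\rangle^4\le C\tau^{2-2\eta}.
\end{equation}
By independence, this moment is
$\langle\E L_i^{\otimes4},\E D^{\otimes4}\,\E R_i^{\otimes4}\rangle$. By \eqref{semi},
$\E L_i^{\otimes4}=\phi_i^{\otimes4}Q^4_t+o(1)$ in $L^2$, where $t=u_{j-1}-s_i$. Let
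$\Box\subset\R^8$ be a cube of side $\sqrt\tau$ with centre $\mathbf z$. Apply
\eqref{smo}, with the origin moved to $\mathbf z$ and $n=\tau N$, to functions
supported in $\Box$. By duality,
$$
\|\phi_i^{\otimes4}Q_t^4\|_{L^2(\Box)}\le C\tau^{-\eta}\,t^{-2}\tau^2\,
\big\|e^{-|\mathbf x-\mathbf z|/(4\sqrt t)}\phi_i^{\otimes4}\big\|_{L^2}
\le C\tau^{2-\eta}e^{-c|\mathbf z|}.
$$
For $t=0$ the final bound is obvious. It also holds for $\E R_i^{\otimes4}$. Indeed,
the proof of the first inequality in \eqref{smo} applies to $Y$, without gaps, and it
uses the cumulants at finitely many times, where Lemma \ref{l_ref} is available.

The kernel $\E D^{\otimes4}$ is the sum of the fourth cumulant and of three tensor
products of two covariances. By \eqref{hs}, each of these terms is summable over the
pairs of cubes once the positions of its one or two clusters are fixed. The factor
$e^{-c|\mathbf z|}$ leaves $O(\tau^{-1})$ positions for each cluster. So the moment is
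at most $C\tau^{4-2\eta}\tau^{-2}+o(1)$, which is \eqref{infl}.

\emph{Step 3. Replacement.} We replace $X_j$ by $Y_j$ for $j=J,\dots,1$. For each $j$,
expand $f$ to second order in $D$ at the point where $Z=P_{u_j-u_{j-1}}$. This is the
mean of $Y_j$. By \eqref{llt} it differs from the mean of $X_j$ by $o(1)$ in operator
norm, which changes $\E f$ by $o(1)$. The first order terms have mean zero. The second
order terms for $X_j$ and $Y_j$ differ by at most
$$
C\sum_{i,i'}\E\big|\langle L_i\otimes L_{i'},\Delta\,R_i\otimes R_{i'}\rangle\big|,
$$
where $\Delta$ is the difference of the covariance operators of $X_j$ and $Y_j$. The
square of each summand is at most
$$
\big\langle\E(L_i\otimes L_{i'})^{\otimes2},\ \Delta^{\otimes2}\,
\E(R_i\otimes R_{i'})^{\otimes2}\big\rangle .
$$
These moments of $L$ and $R$ arise by applying finitely many bounded moment operators
to functions in $L^2$. So the expression tends to zero, by Lemma \ref{l_match}.

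By \eqref{infl}, the upper limit of the Taylor remainders is at most
$C\tau^{3(1-\eta)/2}$. Since $J\le C/\tau$, we conclude that
$$
\limsup_{\eps\to0}|\E f(O)-\E f(\tilde O)|\le C\tau^{(1-3\eta)/2}.
$$
Letting $\tau\to0$ completes the proof.
\end{proof}

The second theorem shows that $N_\eps$ is the first scale with a random limit, and
describes how the variance grows before it.

\begin{thm}\label{t2}
Assume {\bf H1}--{\bf H3}, and let $\phi,\psi\in C_c(\R^2)$. If $n\ge1$ and
$n/N_\eps\to0$, then
$$
\cZ^{\eps,n}_{0,1}(\phi\otimes\psi)\longrightarrow\langle\phi,P_1\psi\rangle
\quad\text{in }L^2(\Omega).
$$
If $\log n/\log N_\eps\to q\in(0,1)$, then
$$
\eps^{-4}\Var\cZ^{\eps,n}_{0,1}(\phi\otimes\psi)\longrightarrow
\frac{\sigma^2}{1-q}\int_0^1\!\!\int_{\R^2}(P_s\phi)^2(P_{1-s}\psi)^2\,dz\,ds .
$$
\end{thm}

\begin{proof}
In the first case $\cN(n)\to0$. For $n\le n_1$ this is Lemma \ref{l_poly}, and for
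larger $n$ it follows from Lemma \ref{l_time} and \eqref{llt}. In the second case,
Lemma \ref{l_time} gives $K^2_n=g(n)\cK+O(g(n)^2)$ and
$\eps^{-4}g(n)\to\sigma^2/(1-q)$. Both claims follow, since $\Sigma\to\mathbf I$ and
$\gamma\to1$.
\end{proof}

\begin{remark}
The time $N_\eps$ is defined through the variance of one fixed observable, and only the
leading order of its logarithm is computed. We have not proved tightness in the time
variables, and we have not treated the degenerate case $\sigma=0$.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ABM} S. Armstrong, A. Bordas, J.-C. Mourrat, Quantitative stochastic
homogenization and regularity theory of parabolic equations, Anal. PDE 11 (2018),
1945--2014.

\bibitem{Aro} D. G. Aronson, Bounds for the fundamental solution of a parabolic
equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{BL} G. Barraquand, P. Le Doussal, Moderate deviations for diffusion in time
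dependent random media, arXiv:1912.11085.

\bibitem{BC} L. Bertini, N. Cancrini, The two-dimensional stochastic heat equation:
renormalizing a multiplicative noise, J. Phys. A 31 (1998), 615--622.

\bibitem{BSW} M. Biskup, M. Salvi, T. Wolff, A central limit theorem for the effective
conductance: linear boundary data and small ellipticity contrasts, Comm. Math. Phys.
328 (2014).

\bibitem{BK} J. Bricmont, A. Kupiainen, Random walks in space time mixing
environments, J. Stat. Phys. 134 (2009).

\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras, The critical 2d stochastic heat flow,
Invent. Math. 233 (2023), 325--460.

\bibitem{Cl} J. Clark, Weak-disorder limit at criticality for directed polymers on
hierarchical graphs, Comm. Math. Phys. 386 (2021).

\bibitem{DHP} H. Drillick, J. Hou, S. Parekh, A universality result for the critical
2d stochastic heat flow, arXiv:2609.15832.

\bibitem{DP} H. Drillick, S. Parekh, Random walks in space-time random media in all
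spatial dimensions: the full subcritical fluctuation regime, preprint.

\bibitem{DPS} H. Drillick, S. Parekh, F. Sau, The critical KPZ scale for the averaging
process, arXiv:2607.21443.

\bibitem{DGO} M. Duerinckx, A. Gloria, F. Otto, The structure of fluctuations in
stochastic homogenization, Comm. Math. Phys. 377 (2020).

\bibitem{GX} J. Geng, Q. Xu, Sharp error estimates in stochastic homogenization of
parabolic systems with time-dependent coefficients, arXiv:2605.18201.

\bibitem{GO} A. Gloria, F. Otto, An optimal variance estimate in stochastic
homogenization of discrete elliptic equations, Ann. Probab. 39 (2011), 779--856.

\bibitem{GM} Y. Gu, J.-C. Mourrat, Scaling limit of fluctuations in stochastic
homogenization, Multiscale Model. Simul. 14 (2016).

\bibitem{GQT} Y. Gu, J. Quastel, L.-C. Tsai, Moments of the 2D SHE at criticality,
Probab. Math. Phys. 2 (2021), 179--219.

\bibitem{GRZ} Y. Gu, L. Ryzhik, O. Zeitouni, The Edwards--Wilkinson limit of the
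random heat equation in dimensions three and higher, Comm. Math. Phys. 363 (2018).

\bibitem{KPP} M. Kleptsyna, A. Piatnitski, A. Popier, Homogenization of random
parabolic operators. Diffusion approximation, Stochastic Process. Appl. 125 (2015);
arXiv:1307.2547.

\bibitem{KPP2} M. Kleptsyna, A. Piatnitski, A. Popier, Higher order homogenization for
random non-autonomous parabolic operators, arXiv:1612.07478.

\bibitem{KPP3} M. Kleptsyna, A. Piatnitski, A. Popier, Homogenization of nonlocal
equations in randomly evolving media. Diffusion approximation, arXiv:2602.09584.

\bibitem{Kot} S. Kotitsas, The heat equation with time-correlated random potential in
$d=2$: Edwards--Wilkinson fluctuations, preprint, 2024.

\bibitem{LP} G. Last, M. Penrose, Poisson process Fock space representation, chaos
expansion and covariance inequalities, Probab. Theory Related Fields 150 (2011),
663--690.

\bibitem{LT} P. Le Doussal, T. Thiery, Diffusion in time-dependent random media and the
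Kardar--Parisi--Zhang equation, Phys. Rev. E 96 (2017).

\bibitem{Par} S. Parekh, Hierarchy of KPZ limits arising from directed random walk
models in random media, arXiv:2401.06073.

\bibitem{Tsai} L.-C. Tsai, Stochastic heat flow by moments, arXiv:2410.14657.

\bibitem{ZKO} V. V. Zhikov, S. M. Kozlov, O. A. Oleinik, Averaging of parabolic
operators, Trudy Moskov. Mat. Obshch. 45 (1982), 182--236.

\end{thebibliography}
\end{document}
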